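\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Self-Repelling Elastic Surfaces Have a Flat Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the self-repelling Gaussian free field on $[-N,N]^2\cap\Z^2$ with
values in $\R^D$, $D\ge3$. Flory's argument predicts an effective radius of
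order $N^{4/(D+2)}$. We prove that there is a low temperature phase in which
the radius is of order $N$. This holds for the model of Mueller and Neuman,
for an open set of coupling ratios, when $D$ is a large multiple of four. It
holds for every $D\ge3$, including the physical case $D=3$, after an
arbitrarily small change of the cube used to define the local time. The main
tool is a Peierls estimate for folds in the presence of massless fluctuations.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Kantor, Kardar and Nelson \cite{KKN86,KKN87} modelled a polymerized membrane
by a $d$-dimensional network of springs in $\R^D$ whose vertices repel each
other. By balancing elastic energy against repulsion, as Flory did for
polymers, they predicted that a piece of side $N$ has radius
\begin{equation}\label{flory}
R_N\sim N^{(d+2)/(D+2)}.
\end{equation}
The first rigorous results are due to Mueller and Neuman \cite{MN1,MN2}. They
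confirmed \eqref{flory} up to logarithms for $d=2$, $D\in\{1,2\}$, and gave
bounds for $d\ge3$, $D\le d$. Their lower bounds rest on a packing argument,
which gives only $N^{d/D}$ when $D>d$, and they left that case open.

The case $d=2<D$ has been disputed for forty years. For $D=3$, renormalization
group calculations \cite{DW} point to a crumpled surface with an exponent near
$4/5$. Most simulations find a flat surface, $R_N\sim N$, although the models
have no explicit bending rigidity; see \cite{PB,BCTT} and the recent study
\cite{CGKC}. For $D\ge5$ the simulations of \cite{Gr} found crumpling. We know
of no rigorous determination of the exponent for any $D>d\ge2$.

In this paper we prove that self-repulsion alone can make the surface flat, so
that \eqref{flory} fails. The difficulty is that a surface can be folded into
a small ball at a cost proportional to the length of the folds. Free energy
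estimates with errors of order $N^2$ do not see this cost. Classical contour
methods \cite{PS,Za} do not apply directly either, because the fluctuations
about a flat state are massless and the interaction has infinite range in the
parameter set. The closest earlier work is that of Adams, Buchholz, Koteck\'y
and M\"uller \cite{ABKM}, who prove local strict convexity of the free energy
at low temperature for smooth finite range gradient models with a single well.
See \cite{BCS} for the present state of non-convex gradient models.

\subsection{Setup}
We write $|\cdot|$ for the maximum norm on $\Z^2$ and for Euclidean norms
elsewhere. Let $B(x,r)=\{y\in\Z^2:|y-x|\le r\}$ and $S_N=B(0,N)$. Let $G$ be
the group of signed permutations of the coordinates of $\R^D$. A
\emph{kernel} is a bounded, compactly supported, $G$-invariant function
$\rho\ge0$ on $\R^D$. For $u:S_N\to\R^D$, taken modulo constants, set
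$\ell_N(z)=\sum_x\rho(z-u(x))$ and
\[
Q_N(du)\propto\exp\Big(-\beta\sum_{\text{edges }xy}|u(x)-u(y)|^2
-\gamma\int_{\R^D}\ell_N(z)^2dz\Big)du .
\]
The effective radius is $R_N=\max_{x,y}|u(x)-u(y)|$. The model of
\cite{MN1,MN2} is the case $\rho=\rho_\square$, the indicator of
$[-1/2,1/2]^D$. With $V=\rho*\rho$ and $\lambda=2\gamma/\beta$, we have
$Q_N\propto e^{-\beta\mathsf H_N}$, where
\[
\mathsf H_N(u)=\sum_{\text{edges }xy}|u(x)-u(y)|^2
+\lambda\sum_{\{x,y\}}V(u(x)-u(y)).
\]
We fix $\lambda$ and take $\beta$ large.

For an integer $b\ge1$ let $\cX$ be the space of maps $B(0,b)\to\R^D$ modulo
constants. It contains the linear maps. Let $\nabla_xu\in\cX$ be the
restriction of $u$ to the \emph{block} $B(x,b)$. Put $\Lambda=S_{N-b}$ and
$\partial\Lambda=\Lambda\setminus S_{N-3b}$. We say that \emph{Condition (P)}
holds if there are $b$, an injective linear map $A:\R^2\to\R^D$, a finite
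symmetric set $Y\ni0$ in $\Z^2$, and a continuous $G$-invariant function $W$
on $\cX$ with the following properties.
\begin{itemize}
\item[(P1)] $W(A)=0$, $W$ is $C^2$ near $A$, and $W\ge c\dist(\cdot,GA)^2$.
\item[(P2)] $V$ vanishes near $Ay$ for every $y\in\Z^2\setminus Y$.
\item[(P3)] Up to an additive constant,
\[
\mathsf H_N=\sum_{x\in\Lambda}W(\nabla_xu)
+\lambda\sum_{\{x,y\}:\,x-y\notin Y}V(u(x)-u(y))+\mathcal B_N,
\]
where $-CN\le\mathcal B_N\le CN+C\sum_{x\in\partial\Lambda}W(\nabla_xu)$.
\end{itemize}
This is a condition on ground states only. We call the elements of $GA$
\emph{wells}.

\subsection{Statement of the main result}

\begin{theorem}\label{main}
\textbf{(i)} For every sufficiently large multiple $D$ of $4$ there is a
nonempty open set of $\lambda$ for which the following holds with
$\rho=\rho_\square$. There are $c,C>0$ such that for all large $\beta$ and
$N$,
\begin{equation}\label{flat}
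Q_N\big[cN\le R_N\le CN\big]\ge1-e^{-N}.
\end{equation}
\textbf{(ii)} For every $D\ge3$ there is $\lambda_D$ such that, for all
$\lambda\ge\lambda_D$ and $\eps>0$, the same conclusion holds for a kernel
with $\|\rho-\rho_\square\|_{L^1}<\eps$.
\end{theorem}

This follows from the next two results. We call a pair $x,y$
\emph{$\eps$-bent} if $|u(y)-u(x)-gA(y-x)|\ge\eps|y-x|$ for all $g\in G$.

\begin{theorem}\label{general}
Condition (P) implies \eqref{flat} for large $\beta$ and $N$. Moreover, given
$\eps>0$, for large $\beta$ and $N$ the following has $Q_N$-probability at
least $1-e^{-N}$. For all $1\le\ell\le N$ and $i=1,2$, at most
$C_\eps(N\ell+N^2/\beta)$ of the pairs $x,x+\ell\e_i$ are $\eps$-bent.
\end{theorem}

\begin{prop}\label{ground}
Condition (P) holds in both cases of Theorem \ref{main}.
\end{prop}

\begin{remark}
Part (i) disproves \eqref{flory} in the model of \cite{MN1}. By Theorem
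\ref{general} the radius of gyration is also of order $N$, so the lower bound
is not due to a few remote vertices.
\end{remark}

\begin{remark}
The kernels in (ii) are explicit; see Section \ref{sec-cube}. As with
$\rho_\square$, their symmetry group is $G$, and the proof uses that the set
of wells is finite. We do not treat rotation invariant kernels, high
temperature, or $\rho_\square$ itself when $D=3$.
\end{remark}

\subsection{Outline of the proof}
Both tail estimates come from comparing two bounds on partition functions,
each accurate up to a factor exponential in a perimeter.

In Section \ref{sec-part} we write the model as a uniformly convex gradient
field perturbed by a gas of defects, and derive the lower bound. The upper
bound is a Peierls estimate (Section \ref{sec-peierls}), in which the pieces
between folds are rotated back to one well and glued together. It is proved by
an induction on size, as in \cite{PS,Za}.

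Gluing is cheap only for convex fields. In Section \ref{sec-rg} we therefore
remove the defects, smallest first, by absorbing their conditional
expectations into the convex Hamiltonian. The polymer algebra is in the spirit
of Brydges and Yau \cite{BY}, but no scale of the field is integrated out, and
the error is essentially squared at each step, as in Newton's method. The
convex estimates (Section \ref{sec-convex}) use a form of Gaussian domination
\cite{FSS}, obtained here from convexity, and the coupling of Funaki and Spohn
\cite{FS}. Sections \ref{sec-large} and \ref{sec-small} complete the proof of
Theorem \ref{general}, and Section \ref{sec-ground} proves Proposition
\ref{ground}.

\section{Lower Bound on the Partition Function}\label{sec-part}
Until Section \ref{sec-ground} we assume (P). Write $u(x)=Ax+\beta^{-1/2}v(x)$
and $\eta_x=\nabla_xv$. Integrals over fields are with respect to Lebesgue
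measure in $v$, with one vertex pinned if no value is prescribed. Let $Z_N$ be
the partition function of the first two terms in (P3). We will construct a
convex Hamiltonian, with partition function $Z(S)$ on a set $S$, and prove the
following.

\begin{prop}\label{lower}
For large $\beta$ and $N$ we have $Z_N\ge C^{-N}Z(\Lambda)$.
\end{prop}

We use a large parameter $T$, and take $\beta$ large in terms of $T$.
Constants $c,C$ do not depend on $T,\beta,N$.

\subsection{Regions}
Let $n=10^4bN$ and $\T=(\Z/n\Z)^2$. Sites are \emph{adjacent} if their blocks
meet, that is, $|x-y|\le2b$. Connectedness refers to this relation, while
\emph{edges} join nearest neighbors. Let $\partial S$ be the set of sites of
$S$ adjacent to $S^c$, and let $\bar S$ be the union of the blocks of $S$. A
set is \emph{small} if its diameter is at most $n/10$. We then regard it as a
subset of $\Z^2$.

A \emph{region} is a small connected set with connected complement, or the
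complement of such a set in $\T$. The boundary of a region is connected. This
holds for any connected set with connected complement in a graph whose cycle
space is generated by triangles \cite{Ti}. The \emph{filling} of a finite
connected set is the complement of the unbounded component of its complement.
Fillings of non-adjacent sets are nested or non-adjacent. A small region $S$
is the filling of $\partial S$, and $|S|\le C|\partial S|^2$. At most $C^m$
connected sets of size $m$ contain a given site.

\subsection{The expansion}
Give $\cX$ the inner product defined by the Hessian of $W$ at $A$. Let
$0\le\chi\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
Set
\[
h(\xi)=\tfrac12|\xi|^2+\chi(|\xi|/T)
\big(\beta W(A+\beta^{-1/2}\xi)-\tfrac12|\xi|^2\big),\quad
H_0(S)=\sum_{x\in S}h(\eta_x).
\]
Then $h-\frac12|\cdot|^2\to0$ in $C^2$ as $\beta\to\infty$. The true weight is
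obtained from $e^{-H_0}$ by multiplying by two kinds of \emph{terms}
$\theta_j$, each with a \emph{support} $X_j$:
\begin{align*}
\theta_x&=\exp\big(h(\eta_x)-\beta W(\nabla_xu)\big),& X_x&=B(x,2b),\\
\theta_{xy}&=\exp\big(-\tfrac12\beta\lambda V(u(x)-u(y))\big),&
X_{xy}&=B(x,40b|x-y|).
\end{align*}
Here $(x,y)$ runs over ordered pairs with $x-y\notin Y$. A term is
\emph{active} if it differs from $1$. An active site has $|\eta_x|>T$. By
(P2), an active pair is $\eps_0$-bent for a constant $\eps_0>0$.

A \emph{hybrid energy} on $\Omega$ is
$\cH=H_0(\Omega)-\sum_{j\in J}\log\theta_j$, where $J$ is a set of sites of
$\Omega$ and pairs in $\bar\Omega$, said to be \emph{switched on}. It is a sum
of nonnegative pair energies and of site energies $E_x$, equal to
$\beta W(\nabla_xu)$ or $h(\eta_x)$. In both cases
$E_x\ge c\beta\dist(\nabla_xu,GA)^2$. Put $E(\Gamma)=\sum_{x\in\Gamma}E_x$. If
every integrated vertex is joined to a fixed one by edges in the blocks of
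$\Gamma$, then integrating along a spanning forest gives
\begin{equation}\label{tree}
\int e^{-E(\Gamma)/4}\le C^{|\Gamma|}.
\end{equation}
Here a set of vertices with prescribed differences may be counted as one
vertex.

For a small region $U$, let $\cH_U$ be the hybrid energy in which exactly the
terms with $X_j\subset U\setminus\partial U$ are on. Let $\hat Z(U|a)$ be the
integral of $e^{-\cH_U}$ given the values $a$ on $\overline{U^c}$. For a small
region $S$ let
\[
F_S=\sum_J\prod_{j\in J}(\theta_j-1),
\]
summed over the families $J$ whose supports lie in $S$ and cover $\partial S$.
Expand a product of terms, and group the supports by the maximal fillings of
their connected components. This gives
\begin{equation}\label{expand}
e^{-\cH_U}=e^{-H_0(U)}\sum_\omega\prod_{S\in\omega}F_S,
\end{equation}
where $\omega$ runs over families of pairwise non-adjacent regions in
$U\setminus\partial U$. By inclusion--exclusion,
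\begin{equation}\label{incl}
F_S=\sum_{I\subset\partial S}(-1)^{|I|}\prod_{X_j\subset S\setminus I}\theta_j .
\end{equation}

\subsection{Convex Hamiltonians}
For arbitrary $\eta\in\cX^\T$ we consider Hamiltonians
\begin{equation}\label{ham}
H_k(\eta)=\tfrac12\|\eta\|^2+\sum_{j=0}^k\sum_x\Phi_{j,x}(\eta),\qquad
\sum_j\eps_jr_j^4\le\eps_* .
\end{equation}
Here $\|\cdot\|$ is the $\ell^2$ norm,
$\Phi_{0,x}=h(\eta_x)-\frac12|\eta_x|^2$ and $r_0=1$. The functions
$\Phi_{j,x}$ are translates of one another, depend on $\eta$ in $B(x,r_j)$,
and have $C^2$ norm at most $\eps_j$. The constant $\eps_*$ is small, so the
Hessian of $H_k$ lies between $1/2$ and $2$. Let $H_k(S)$ be $H_0(S)$ plus the
$\Phi_{j,x}$ with $j\ge1$ and $B(x,r_j)\subset S$. Splitting $H_k$ along a
partition changes it by at most the total size of the boundaries.

On $\T$ we integrate over $\eta=M+\nabla f$, with $f$ periodic and $M$ a fixed
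linear map, the \emph{slope}. Let $M_k$ maximize $\int e^{-H_k}$. With this
slope, let $Z_k(S)$ be the integral of $e^{-H_k(S)}$ over fields on $\bar S$,
and let $\E_k$ be the Gibbs expectation on $\T$. For small $S$ the slope plays
no role in $Z_k(S)$. With slope $M_k$ we also define
\[
\hat Z_k(\T)=\int e^{-H_0}\sum_\omega\prod_{S\in\omega}F_S,
\]
summed over families of pairwise non-adjacent small regions.

\begin{lemma}\label{glue}
There are constants $C_1,C$, uniform over \eqref{ham}, with the following
properties. Call a function $K\ge0$ of $\eta|_S$ \emph{$k$-admissible} if
$\int K\le C_1^{-|\partial S|}Z_k(S)$.
\begin{itemize}
\item[\textbf{(i)}] If $S_i$ are pairwise non-adjacent regions with
$k$-admissible functions $K_i$, then $\E_k\prod_iK_ie^{H_k(S_i)}\le1$.
\item[\textbf{(ii)}] If $S$ is a small region or $\T$, the $U_i\subset S$ are
disjoint regions, and $\Gamma=S\setminus\bigcup U_i$, then
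\[
\prod_iZ_k(U_i)\le C^{|\Gamma|+|\partial S|+\sum|\partial U_i|}Z_k(S).
\]
Also $Z_k(\T)\le C^{|\partial S|}Z_k(S)Z_k(S^c)$ for every small region $S$.
\end{itemize}
\end{lemma}

For a large even integer $\tau$ put
\[
r_{k+1}=\tau^32^kr_k,\qquad\nu_k=e^{\tau2^k/2},\qquad
k_*=\max\{k:r_k\le n/100\}.
\]
Then $n^2\le\nu_{k_*}/10$. Call a small region $S$ \emph{$k$-stable} if
$e^{2\tau|\partial S|}|F_S|e^{-H_0(S)}$ is $k$-admissible.

\begin{prop}\label{rg}
Let $\tau$ be a large enough constant. There is a recursive construction which
produces $H_{k+1}$ of the form \eqref{ham} from $H_0,\dots,H_k$, provided that
$k<k_*$ and that all small regions with $|S|\le\nu_k$ are $k$-stable. Whenever
$H_k$ has been constructed, the following hold.
\begin{itemize}
\item[\textbf{(i)}] If $U$ is a small region, $|U|\le\nu_k$, and all regions
in $U\setminus\partial U$ are $k$-stable, then
\begin{equation}\label{upper}
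\sup_a\hat Z(U|a)\le C^{|\partial U|}Z_k(U).
\end{equation}
\item[\textbf{(ii)}] If $k=k_*$ and all small regions are $k$-stable, then
$\hat Z_k(\T)\ge Z_k(\T)/2$.
\end{itemize}
\end{prop}

Outside Section \ref{sec-rg} we regard $\tau$ as a constant. Given a hybrid
energy on $\Omega$, call a site \emph{hot} if $E_x\ge t:=c_0T^2$, and
\emph{cold} otherwise. We choose $c_0$ so that each cold site has
$|g^{-1}\nabla_xu-A|\le T\beta^{-1/2}$ for some $g\in G$, and so that
$|\eta_x|\le T$ at a cold site whose term is off. A site of $\Omega$ is
\emph{bad} if it is equal or adjacent to a hot site. Given $\Gamma_0$, let
$\Gamma$ be the union of $\Gamma_0$ and the components of the bad set that
meet it or are adjacent to it.

\begin{lemma}\label{peierls}
Let $\Omega=S\setminus S'$, where $S$ is a small region and
$S'\subset S\setminus\partial S$ is a region or is empty, with
$Z_k(\emptyset)=1$. Suppose that \eqref{upper} holds for all regions
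$U\subset\Omega$. Let $\Gamma_0$ be connected,
$\partial\Omega\subset\Gamma_0\subset\Omega$, and let $\cH$ be a hybrid energy
in which all terms supported in $\Omega\setminus\Gamma_0$ are on. If $T$ is
large then, for any fixed values on $\bar\Gamma_0$,
\[
\int e^{-\cH+E(\Gamma)/2}\le
C^{|\Gamma_0|}e^{-E(\Gamma_0)/4}\,Z_k(S)/Z_k(S').
\]
\end{lemma}

\begin{prop}\label{holes}
For $T$ and then $\beta$ large, $H_k$ exists for all $k\le k_*$, and every
small region with $|S|\le\nu_k$ satisfies
\[
\int|F_S|e^{-H_0(S)}\le e^{-cT^2|\partial S|}Z_k(S).
\]
\end{prop}

We postpone these four proofs to Sections
\ref{sec-peierls}--\ref{sec-convex}. From now on $Z=Z_{k_*}$. By Propositions
\ref{rg} and \ref{holes}, \eqref{upper} holds with $k=k_*$ for every small
region.

\subsection{Proof of Proposition \ref{lower}}
Let $\mathcal G\subset\T$ be a square grid of mesh $n/20$, made of strips of
width $2b$, with $0$ at the center of one of its squares. Then
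$|\mathcal G|\le CN$. In $\hat Z_{k_*}(\T)$, fix the family $\omega_0$ of
regions that meet $\mathcal G$ or are adjacent to it. The components $U$ of
the complement of $\mathcal G\cup\bigcup_{S\in\omega_0}S$ are small regions.
By \eqref{expand}, summing over the remaining regions and integrating inside
each $U$ gives $\prod_U\hat Z(U|a)$. Now apply \eqref{upper}, then
\eqref{tree} on the rest of the grid, then Proposition \ref{holes} and Lemma
\ref{glue}(ii). The contribution of $\omega_0$ has modulus at most
\begin{equation}\label{om}
C^NZ(\T)\prod_{S\in\omega_0}\big(Ce^{-cT^2}\big)^{|\partial S|}.
\end{equation}
Each $\partial S$ comes within $2b$ of $\mathcal G$. So for large $T$ these
products sum to at most $C^N$, even with $c/2$ in place of $c$. If some
$S\in\omega_0$ meets $B(0,100bN)$, then $|\partial S|\ge N$. Such families
therefore contribute at most $Z(\T)/4$ in total.

For the other families, one component $U_0$ contains $B(0,100bN)$, so all
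terms appearing in $Z_N$ are on in $\cH_{U_0}$. Drop the remaining pairs whose
support meets $\Lambda$. Apply Lemma \ref{peierls} to
$\Omega=U_0\setminus\Lambda$, with $\Gamma_0$ consisting of $\partial\Omega$
and a path joining its two parts. Together with \eqref{tree} this gives
\[
\hat Z(U_0|a)\le C^{|\partial U_0|+N}Z(U_0)\,Z_N/Z(\Lambda).
\]
Thus \eqref{om} holds for these families with the extra factor
$Z_N/Z(\Lambda)$. By Proposition \ref{rg}(ii),
$Z(\T)/4\le C^NZ(\T)Z_N/Z(\Lambda)$. \qed

\section{Proofs of Lemma \ref{peierls} and Proposition \ref{holes}}
\label{sec-peierls}
Cold nearest neighbors are close to the same well, since their blocks share a
unit square. Hence so are all sites within $2b$ of a connected set of non-bad
sites in $\Omega\setminus\partial\Omega$.

\begin{proof}[Proof of Lemma \ref{peierls}]
Fix the value of the connected set $\Gamma$. Each site of
$\Gamma\setminus\Gamma_0$ is within $2b$ of a hot site of $\Gamma$, so
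$E(\Gamma)\ge ct|\Gamma\setminus\Gamma_0|$.

Each component $U$ of $\Omega\setminus\Gamma$ is a region, and $\partial U$
has no bad site. So all sites within $2b$ of $\partial U$ are cold and close
to one well $g_UA$. At these sites $E_x=\beta W(\nabla_xu)$, which also equals
the value of $h$ for the field $g_U^{-1}u$. At the other sites of $U$ the site
term is on in both $\cH$ and $\cH_U$. Since $W$ and $V$ are $G$-invariant and
$V\ge0$,
\[
\cH(u)\ge E(\Gamma)+\sum_U\cH_U(g_U^{-1}u).
\]
Sum over the $g_U$ and integrate inside each $U$. By \eqref{upper}, and Lemma
\ref{glue}(ii) applied to the sets $U$ and $S'$, the result is at most
$C^{|\Gamma|}Z_k(S)/Z_k(S')$. The remaining factor satisfies
\[
e^{-E(\Gamma)/2}\le e^{-ct|\Gamma\setminus\Gamma_0|/4}
e^{-E(\Gamma_0)/4}e^{-E(\Gamma\setminus\Gamma_0)/4}.
\]
Integrate over $\bar\Gamma\setminus\bar\Gamma_0$ using \eqref{tree}. There are
at most $C^{|\Gamma_0|+m}$ choices of $\Gamma$ with
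$|\Gamma\setminus\Gamma_0|=m$, so the sum converges when $t$ is large.
\end{proof}

\begin{lemma}\label{bent}
Let $\eps>0$ and let $\beta$ be large. Suppose that $x,y$ is $\eps$-bent,
$r=|x-y|\ge1$, $B(x,10br)\subset\Omega$, and $\Gamma_0$ contains a path $\pi$
from $x$ to $y$ made of one horizontal and one vertical segment. Then
$E(\Gamma\cap B(x,10br))\ge c_\eps\beta r$.
\end{lemma}

\begin{proof}
Fix $\delta$ much smaller than $\eps$ and than the distance between wells.
Call a site $\delta$-bad if it is within $2b$ of a site $z$ with
$\dist(\nabla_zu,GA)\ge\delta$. Such a $z$ has $E_z\ge c\delta^2\beta\ge t$.
So the $\delta$-bad components that meet $\pi$ lie in $\Gamma$.

Suppose the conclusion fails. Then these components have at most
$Cc_\eps\delta^{-2}r$ sites in $B(x,8br)$. For small $c_\eps$ they therefore
lie in $B(x,4br)$, and their fillings cover at most $Cc_\eps\delta^{-2}r$
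sites of $\pi$. The outer boundary of a filling is connected and has no
$\delta$-bad site, so it is close to a single well. It follows that all
uncovered sites of $\pi$ are within $\delta$ of one well $gA$. At a covered
site $z$, the increment of $u$ along $\pi$ is at most $C+CE_z/\beta$. Summing
along $\pi$,
\[
|u(y)-u(x)-gA(y-x)|\le C\delta r+Cc_\eps\delta^{-2}r<\eps r,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{holes}]
For large $T$ the claimed bound implies $k$-stability. We use induction on $k$
and, for fixed $k$, on $|S|$. By Proposition \ref{rg} we may then assume that
$H_k$ exists and that \eqref{upper} holds for all regions $U\subset S$.

By definition, $F_S=0$ unless $\partial S$ is covered by supports of active
terms contained in $S$. By \eqref{incl} it suffices to bound the integral of
$e^{-\cH}$ over this event, for each of $2^{|\partial S|}$ hybrid energies. In
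each of them the site terms on $\partial S$ are off.

Suppose $z\in\partial S$ is covered by an active site $x$. A monotone path
from $z$ to $x$ lies in $X_x\subset S$. If all its sites were cold, they would
be close to the well at $z$, which is $A$, and $x$ would be inactive. So there
is a hot site within $2b$ of $z$.

Next consider the active pairs $(x,y)$ whose support lies in $S$ and meets
$\partial S$. With $r=|x-y|$ we have $40br<\dist(x,S^c)\le42br$. Choose a
maximal subfamily $(x_i,y_i)$, with lengths $\ell_i=|x_i-y_i|$, for which the
squares $B(x_i,10b\ell_i)$ are disjoint. For any other such pair, $B(x,10br)$
meets some $B(x_i,10b\ell_i)$. Then $r/2\le\ell_i\le2r$ and $x_i\in X_{xy}$. A
union of squares of radius $O(\ell_i)$ through $x_i$ is bounded by four
monotone staircases. If it lies in $S$, it therefore contains only $O(\ell_i)$
sites of $\partial S$. Hence
\[
|\partial S|\le C\,\#\{\text{hot sites within $2b$ of }\partial S\}
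+C\sum_i\ell_i .
\]
Let $\Gamma_0$ consist of the sites of $S$ within $4b$ of $S^c$, a path from
each $x_i$ to $y_i$ as in Lemma \ref{bent}, and a shortest path from each
$x_i$ to $\partial S$. This set is connected, and
$|\Gamma_0|\le C(|\partial S|+\sum\ell_i)$. By Lemma \ref{bent},
$E(\Gamma)\ge ct|\Gamma_0|$. Lemma \ref{peierls} and \eqref{tree} now give
\[
\int|F_S|e^{-H_0(S)}\le2^{|\partial S|}Z_k(S)
\sum_{\Gamma_0}\big(Ce^{-ct/2}\big)^{|\Gamma_0|},
\]
summed over connected sets $\Gamma_0\supset\partial S$. The claim follows for
large $T$.
\end{proof}

\section{Proof of Proposition \ref{rg}}\label{sec-rg}
Let $B=B(x,L)$, where $L$ is large and $100(r_k+b)\le L\le n/100$. Let $\cL_B$
be the space of fields $\nabla f$ with $f=0$ on $\overline{B^c}$. Let
$\E_k^B$ be the Gibbs average for $H_k$ over $\eta+\cL_B$. It is a function of
the gradient field $\eta$ on $B(x,2L)$. We measure the size of the boundary
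data by
\[
\cD=\dist\big((\eta-M_k)\mathbf1_B,\cL_B\big).
\]
The next lemma is proved in Section \ref{sec-convex}. Its constants do not
depend on $\tau$.

\begin{lemma}\label{box}
\textbf{(i)} If in Lemma \ref{glue}(i) the $S_i$ lie in $B(x,L/4)$ and
$\sum|\partial S_i|\le L^{1/40}$, then
$\E_k^B\prod_iK_ie^{H_k(S_i)}\le C\exp(CL^{-17/10}\cD^2)$.

\textbf{(ii)} $\int e^{c\cD^2-H_k(B)}\le C^LZ_k(B)$.

\textbf{(iii)} If $F$ depends on $\eta$ in $B(x,L/4)$, and $\E_k^B|F|\le p$
whenever $\cD^2\le3L^{3/2}$, then $\chi(\cD^2/L^{3/2})\E_k^BF$ extends to a
function on $\cX^{B(x,2L)}$ with $C^2$ norm at most $L^Cp$.
\end{lemma}

\subsection{The inductive representation}
An \emph{object} of level $k$ consists of the following data:
\begin{itemize}
\item an integer \emph{mass} $m$ and a \emph{weight} $w\ge0$;
\item a connected \emph{skeleton} $P$, covered by at most $m$ squares of
radius $3r_k$;
\item pairwise non-adjacent regions $S_i$, its \emph{holes}, with
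$\partial S_i\subset P$ and $\sum|\partial S_i|\le m$, each carrying a
function $K_i\ge0$ of $\eta|_{S_i}$;
\item a function $F$ of $\eta$ on the \emph{support} $P\cup\bigcup S_i$, with
\[
|F|\le w\prod_iK_ie^{H_k(S_i)}.
\]
\end{itemize}
We construct a finite translation invariant family of objects, with masses at
least $2^k$, such that
\begin{equation}\label{norm}
\sum_{\text{objects with }0\in P}we^{\tau_km}\le1,\qquad
\tau/2\le\tau_k\le\tau .
\end{equation}
Let $\Xi_k$ be the sum of $\prod F$ over all sets of objects with pairwise
non-adjacent supports. We will arrange that, for every slope,
$\int e^{-H_k}\Xi_k$ does not depend on $k$.

At level $0$ take $\tau_0=\tau$, and one object for each small region $S$,
with hole $S$ and
\[
P=\partial S,\quad m=|\partial S|,\quad F=F_S,\quad w=e^{-2\tau m},\quad
K=e^{2\tau m}|F_S|e^{-H_0(S)}.
\]
All later holes will be either these, or squares whose functions are
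admissible at every later level.

To prove \eqref{upper} we also use a variant $\Xi_k'$, in which each set of
objects contains exactly one additional \emph{special} object. At level $0$
there is a single special object. It has hole $S_0=U^c$, skeleton
$\partial S_0$, mass $|\partial S_0|$, weight $1$ and function
$K_0e^{H_0(S_0)}$, where $K_0\ge0$ is arbitrary. At level $k$ the special
objects will all have $S_0$ among their holes, and will satisfy
\begin{equation}\label{special}
\sum_{\text{special}}we^{\tau_km}\le e^{\tau|\partial S_0|}.
\end{equation}

\subsection{The counterterm}
Put $r=r_{k+1}$, $L=r/2$, $p=e^{-\tau_k2^k}$, $B_x=B(x,L)$ and
$\hat B_x=B(x,3r)$. Call an ordinary object \emph{light} if $m<2^{k+1}$. Root
each light object at a site of its skeleton, in a translation covariant way.
If its root is $x$, then it is supported in $B(x,L/4)$, and $m\le L^{1/40}$.
Its holes from level $0$ have at most $C4^k\le\nu_k$ sites, so all its holes
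are $k$-admissible.

Let $F_x$ be the sum of the functions of the light objects rooted at $x$. By
\eqref{norm} and Lemma \ref{box}(i),
\begin{equation}\label{light}
\E_k^{B_x}|F_x|\le Cp\exp(CL^{-17/10}\cD^2).
\end{equation}
Define
\[
\kappa_x=\chi(\cD^2/L^{3/2})\,\E_k^{B_x}F_x,\qquad
\Phi_{k+1,x}=\log(1-\kappa_x).
\]
Then $|\kappa_x|\le Cp$, and Lemma \ref{box}(iii) gives $\eps_{k+1}\le r^Cp$.
Since $\log r_{k+1}\le C(k+1)^2\log\tau$, the summability condition in
\eqref{ham} holds when $\tau$ and $\beta$ are large.

\subsection{Regrouping}
We have $e^{-H_k}=e^{-H_{k+1}}\prod_x(1-\kappa_x)$. Fix a set of objects. If
$B(x,r)$ lies in one of their holes $S$, absorb $1-\kappa_x$ into that object.
This turns $e^{H_k(S)}$ into $e^{H_{k+1}(S)}$. Expand the product of the other
factors. Each resulting summand is a product of \emph{items} of three kinds:
\begin{itemize}
\item objects that are not light, with their old skeletons;
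\item light objects, whose skeleton we enlarge to $\hat B_x$, where $x$ is the
root;
\item factors $-\kappa_x$, with skeleton $\hat B_x$, mass $2^k$ and weight
$Cp$.
\end{itemize}
Group the items into \emph{clusters} by adjacency of their supports. No
$\hat B_x$ lies inside a hole of another item, so this is the same as grouping
by adjacency of skeletons. All restrictions on the items are internal to
clusters. Each cluster defines an object of level $k+1$: add the masses,
multiply the weights and functions, and take unions of skeletons and of the
families of holes.

Let $\delta=10\cdot2^{-k}\log r$ and $\tau_{k+1}=\tau_k-2\delta$. The sum of
these decrements is $O(\log\tau)$, so $\tau_{k+1}\ge\tau/2$. Write
$\tilde w=we^{\tau_{k+1}m}$. By \eqref{norm}, the ordinary items whose
skeleton contains a given site satisfy
\[
\sum\tilde we^{\delta m}\le Cr^2e^{-\delta2^k}=Cr^{-8}.
\]
At most $Cr^2m$ sites are adjacent to the skeleton of an item of mass $m$, and
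$Cr^{-6}\le\delta$. Summing over spanning trees one generation at a time, as
in \cite{KP}, shows that the sum of $\prod\tilde w$ over the clusters formed
from a given item and further ordinary items is at most
$\tilde we^{\delta m}$. This preserves \eqref{special}. It also shows that the
ordinary clusters contribute at most $Cr^{-8}$ to \eqref{norm} at level $k+1$.

\subsection{Cancellation}
The only ordinary clusters of mass less than $2^{k+1}$ consist of a single
light object or a single factor $-\kappa_x$. For given $x$ they all have
support $\hat B_x$, and they add up to $J_x=F_x-\kappa_x$. No other cluster in
the same product depends on $\eta$ in $B_x$. We may therefore replace $J_x$ by
\[
J_x'=\E_{k+1}^{B_x}J_x
=\E_k^{B_x}[J_xe^{-\Delta}]\big/\E_k^{B_x}[e^{-\Delta}]
\]
without changing the integral. Here $\Delta$ is the sum of the $\Phi_{k+1,y}$
for which $B(y,r)$ meets $B_x$. Thus $|\Delta|\le Cr^2p$, and $J_x'$ depends
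only on $\eta$ in $\hat B_x$. We split $J_x'$ into two objects with skeleton
$\hat B_x$.

If $\cD^2\le L^{3/2}$, then $\E_k^{B_x}J_x=0$, so $|J_x'|\le Cr^2p^2$ by
\eqref{light}. This part is an object without holes, of mass $2^{k+1}$ and
weight $Cr^2p^2$. These objects contribute at most
$Cr^4e^{-2\delta2^{k+1}}\le Cr^{-8}$ to \eqref{norm}.

The other part is an object with hole $B_x$, mass
$m=|\partial B_x|\ge2^{k+1}$, weight $e^{-2\tau m}$, and
\[
K=Ce^{2\tau m}\mathbf1_{\{\cD^2>L^{3/2}\}}
\exp\big(CL^{-17/10}\cD^2-H_k(B_x)\big).
\]
Lemma \ref{box}(ii) gives $\int K\le e^{C\tau L-cL^{3/2}}Z_k(B_x)$. Since
$L\ge\tau^3/2$, this $K$ is $k$-admissible. It remains admissible, because
$H_j(B_x)=H_k(B_x)$ for $j>k$. These objects contribute at most
$Cr^2e^{-\tau m}$ to \eqref{norm}. The three contributions total less than
$1$, which completes the induction.

\subsection{Conclusion}
Take slope $M_k$. If all the holes involved are $k$-admissible, Lemma
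\ref{glue}(i) gives $|\E_k\prod F|\le\prod w$. In case (ii) this yields
\[
|\E_k\Xi_k-1|\le\exp(n^2/\nu_k)-1\le\tfrac12,
\]
as required. In case (i) take any $K_0$ with
$\int K_0=C_1^{-|\partial S_0|}Z_k(S_0)$. All other holes that occur, and all
ordinary objects, lie in $U\setminus\partial U$. By \eqref{expand},
\eqref{norm} and \eqref{special},
\[
\int K_0\,\hat Z(U|a)=Z_k(\T)\,\E_k\Xi_k'
\le Z_k(\T)e^{\tau|\partial S_0|}e^{|U|/\nu_k}.
\]
Since $K_0$ is arbitrary,
$\hat Z(U|a)\le C^{|\partial U|}Z_k(\T)/Z_k(S_0)$ for almost every $a$. By
Fatou's lemma this holds for every $a$. Lemma \ref{glue}(ii) now gives
\eqref{upper}. \qed

\section{Proofs of Lemmas \ref{glue} and \ref{box}}\label{sec-convex}
We drop the index $k$ and write $H=\frac12\|\eta\|^2+\Phi$. We use three
standard facts \cite{BL,Le}. Marginals of log-concave functions are
log-concave (Pr\'ekopa's theorem). A Gibbs measure whose Hamiltonian has
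Hessian at least $1/2$ has covariance at most $2$. Under such a measure, a
$1$-Lipschitz function deviates from its mean by more than $s$ with
probability at most $2e^{-s^2/4}$.

\subsection{Domination and gluing}
Let $\cL$ be either $\cL_B$ or the space $\cL_\T$ of all periodic gradients.
Put $\cZ(\eta)=\int_\cL e^{-H(\eta+\zeta)}d\zeta$, and let $\sigma$ be the
mean of $\nabla H$ over $\eta+\cL$. Integration by parts gives
$\sigma\perp\cL$. Since $H-\frac14\dist(\cdot,\cL)^2$ is convex, Pr\'ekopa's
theorem gives, for every $\xi\in\cX^\T$,
\begin{equation}\label{prek}
\cZ(\eta+\xi)\le\cZ(\eta)
\exp\big(-\langle\sigma,\xi\rangle-\tfrac14\dist(\xi,\cL)^2\big).
\end{equation}

On the torus with $\eta=M$, the field $\sigma$ is a constant
$\bar\sigma\in\cX$. It is orthogonal to all linear maps by the choice of $M$.
Since also $\bar\sigma=M+O(\eps_*)$, both $\bar\sigma$ and $M$ are bounded.
Write $\bar\sigma\cdot\xi_0=\sum_es_e\cdot\xi_0(e)$, where $\xi_0(e)$ is the
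increment along an edge $e$ of the block. The bounded vectors $s_e$ sum to
zero in each direction. Thus an edge of $\T$ contributes nothing to
$\langle\bar\sigma,\xi\rangle$ if all blocks containing it assign it the same
increment. Adding a gradient to $\xi$ does not change the contribution of any
edge. If the blocks of $\xi$ disagree on at most $m$ edges, it follows that
\begin{equation}\label{gd}
|\langle\bar\sigma,\xi\rangle|\le C\sqrt m\dist(\xi,\cL_\T),
\quad\text{and so}\quad\cZ(M+\xi)\le C^mZ(\T).
\end{equation}

We need two more observations. First, the upper bound on the Hessian and
Jensen's inequality on a symmetric cube give
\begin{equation}\label{free}
e^{-H(\eta)}\le C^{|I|}\int e^{-H(\eta+\nabla f)}df,
\end{equation}
where $f$ ranges over functions supported on a set $I$ of vertices. The same
holds for $H(S)$. Second, for a region $S$ let $Z(S|a)$ be the integral of
$e^{-H(S)}$ given the values $a$ on $\overline{\partial S}$, and let $a_S$
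maximize it. By Pr\'ekopa's theorem,
$Z(S|a)\le Z(S|a_S)\exp(-\frac14\sum_{\partial S}|\nabla_x(a-a_S)|^2)$. Since
$\partial S$ is connected,
\begin{equation}\label{mode}
Z(S)\le C^{|\partial S|}Z(S|a_S).
\end{equation}

\begin{proof}[Proof of Lemma \ref{glue}]
(i) Let $m=\sum|\partial S_i|$, and split $H$ between the $S_i$ and the rest.
Let $Z_{\rm out}(a)$ be the partition function of the rest, given the values
$a_i$ on each $\overline{\partial S_i}$ modulo constants. By \eqref{mode},
\[
\int e^{-H}\prod_iK_ie^{H(S_i)}
\le(C/C_1)^m\sup_aZ_{\rm out}(a)\prod_iZ(S_i|a_{S_i}).
\]
Extend $a_{S_i}-a_i$ to $\bar S_i$. Let $\xi$ be its gradient on $S_i$, and
zero outside the $S_i$. The blocks of $\xi$ disagree on $O(m)$ edges. Up to a
factor $C^m$, the product on the right is the integral defining
$\cZ(\eta+\xi)$, with the gradients on the $\partial S_i$ held fixed.
Releasing them by \eqref{free} gives, for either choice of $\cL$,
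\begin{equation}\label{dom}
\E\prod_iK_ie^{H(S_i)}\le(C/C_1)^m\sup_\xi\cZ(\eta+\xi)/\cZ(\eta).
\end{equation}
On the torus we conclude by \eqref{gd}, taking $C_1$ large.

(ii) First let $S=\T$ and $m=|\Gamma|+\sum|\partial U_i|$. Take
$\xi=\nabla a_{U_i}$ on $U_i$ and $\xi=-M$ on $\Gamma$. Up to a factor $C^m$,
the product $\prod Z(U_i|a_{U_i})$ is the integral defining $\cZ(M+\xi)$ with
$O(m)$ vertices held fixed. Now use \eqref{mode}, \eqref{free} and \eqref{gd}.
For the last assertion of (ii), fix the field on $\bar S$, integrate
$e^{-H(S^c)}$ over the other vertices, and release $\bar S\cap\overline{S^c}$
by \eqref{free}. The case of a small region $S$ follows by adding $S^c$ to the
family $U_i$.
\end{proof}

\subsection{The mean stress in a box}
For $\cL=\cL_B$ we claim that
\begin{equation}\label{stress}
|\sigma_y-\bar\sigma|\le CL^{-9/10}(\cD+L^{1/2}),\qquad y\in B(x,L/4).
\end{equation}
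Let $\Pi$ be the orthogonal projection onto $\cL_B$. For fields on $B$ define
\[
[w]=\sup_{s\ge1}s^{-9/10}\|w\|_{B\cap B(y,s)} .
\]
A gradient field that is orthogonal to $\cL_{B(y,s)}$ is the gradient of a
solution of a constant coefficient elliptic system. It obeys the interior
estimate $\sup_{B(y,s/2)}|w|\le Cs^{-1}\|w\|_{B(y,s)}$, which follows from
Caccioppoli's inequality for iterated differences and the Sobolev inequality.
Hence $[w]\le CL^{-9/10}\|w\|$ for gradient fields on $B$ orthogonal to
$\cL_B$. Also $[\Pi w]\le C[w]$ for every $w$. Indeed, if $w_j$ is the part of
$w$ at distance about $2^j$ from $y$, then
\[
\|\Pi w_j\|_{B(y,s)}\le C\min(1,s2^{-j})\|w_j\|
\le C\min(1,s2^{-j})2^{9j/10}[w],
\]
and we may sum over $j$.

Given two boundary conditions $\eta,\eta'$, run the Langevin dynamics on
$\eta+\cL_B$ and $\eta'+\cL_B$ with the same noise, each in equilibrium. Their
difference on $B$ is $w=w^0+\Pi w$. Here $w^0\perp\cL_B$ does not depend on
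time, $\|w^0\|\le\cD(\eta)+\cD(\eta')$, and
\[
\partial_t\Pi w=-\Pi w-\Pi\big(\nabla\Phi(\eta_t)-\nabla\Phi(\eta_t')\big).
\]
To bound the contribution of $\Phi_j$, use its Hessian bound at sites more
than $2r_j$ from $B^c$, and its gradient bound at the other sites. This gives
\[
[\nabla\Phi(\eta_t)-\nabla\Phi(\eta_t')]
\le C\sum_j\eps_jr_j^4\,\big([w]+L^{-9/10}L^{1/2}\big).
\]
For small $\eps_*$, Gronwall's inequality yields
$\limsup_t[w]\le CL^{-9/10}(\|w^0\|+L^{1/2})$. The two values of $\nabla_yH$
differ by at most $C[w]$, so the same bound holds for
$|\sigma_y(\eta)-\sigma_y(\eta')|$.

Finally, average $\eta'$ over the torus measure. The mean of $\sigma_y(\eta')$
is $\bar\sigma$. Moreover $\cD$ is the norm of a projection of rank $O(L)$ of
the centered field $\eta'-M$, so the covariance bound gives
\begin{equation}\label{rank}
\E\cD^2\le CL .
\end{equation}
This proves \eqref{stress}.

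\begin{proof}[Proof of Lemma \ref{box}]
(i) Let $\xi$ be as in \eqref{dom}. Let $\nabla f$ be the nearest point of
$\cL_B$, at distance $\delta$. On the connected set $\partial(S_i^c)$ we have
$\xi=0$, so on its blocks $f$ is within $Cm\delta$ of a constant $c_i$. Let
$f'=f-c_i$ on $\bar S_i\setminus\overline{S_i^c}$, and $f'=0$ elsewhere. Then
$\xi-\nabla f'$ is supported on $\bigcup S_i$ and has $\ell^1$ norm at most
$Cm^2\delta$. Both $\sigma$ and $\bar\sigma$ are orthogonal to $\nabla f'$. So
\eqref{gd} and \eqref{stress} give
\[
|\langle\sigma,\xi\rangle|\le
C\delta\big(\sqrt m+m^2L^{-9/10}(\cD+L^{1/2})\big).
\]
Insert this in \eqref{prek} and \eqref{dom}, maximize over $\delta$, and use
$m^4\le L^{1/10}$. Here too $C_1$ is taken large.

(ii) By \eqref{rank}, an event $\{\cD^2\le CL\}$ has probability at least
$1/2$ on the torus. By Lemma \ref{glue}(i), it has probability at least
$C^{-L}$ under $e^{-H(B)}/Z(B)$. Since $\cD$ is $1$-Lipschitz, concentration
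shows that its mean under this measure is at most $CL^{1/2}$, and then gives
(ii).

(iii) Keep only the terms of $H$ that involve $B$. Then
$\E^BF=\mathcal N_F/\cZ$, where
$\mathcal N_F(\eta)=\int_{\cL_B}(Fe^{-H})(\eta+\zeta)d\zeta$. Consider a
direction $\xi$ which is a gradient field of norm $1$ on $B(x,2L)$.
Subtracting an element of $\cL_B$, we may assume that $\xi=0$ on $B(x,L/4)$
and $\|\xi\|\le CL^2$. Then the derivatives of $\mathcal N_F$ fall only on
$e^{-H}$. With $s=L^{-4}$, the Hessian bound gives
\[
|\partial_\xi^je^{-H}|\le L^C\sum_\pm e^{-H(\cdot\pm s\xi)},\qquad j=1,2.
\]
For $\cD^2\le2L^{3/2}$ it follows that
$|\partial_\xi^j\mathcal N_F|\le L^Cp\sum_\pm\cZ(\eta\pm s\xi)$. Since
$\Pi\sigma=0$ and $\nabla\Phi$ is bounded at each site,
$\|\sigma\|\le\cD+CL$. Thus $\cZ(\eta\pm s\xi)\le C\cZ(\eta)$ by \eqref{prek}.
The same bounds hold for $\cZ$, with $p=1$. The quotient rule gives the $C^2$
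bound on gradient fields. Composing with the orthogonal projection onto the
gradient fields on $B(x,2L)$ gives the extension.
\end{proof}

\section{Large distance tail estimates}\label{sec-large}
Let $\tilde Q$ be the Gibbs measure with partition function $Z_N$. Its energy
is the hybrid energy on $\Lambda$ with all terms on. By Lemma \ref{peierls},
\eqref{tree} and Proposition \ref{lower}, every connected $\Gamma_0$ with
$\partial\Lambda\subset\Gamma_0\subset\Lambda$ satisfies
\[
\E^{\tilde Q}e^{E(\Gamma)/2}\le C^{|\Gamma_0|}.
\]
Taking $\Gamma_0=\partial\Lambda$ and using (P3), we get
$\E^{\tilde Q}\mathcal B_N\le CN$. Jensen's inequality and
$\mathcal B_N\ge-CN$ then give $dQ_N/d\tilde Q\le e^{C\beta N}$. Hence
\[
Q_N\big[E(\Gamma)\ge C(\beta N+|\Gamma_0|)\big]\le e^{-2N}.
\]
For $1\le\ell\le N$, let $\Gamma_0$ consist of $\partial\Lambda$ and every
$\ell$-th row, or every $\ell$-th column, of $\Lambda$. Counting all shifts,
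there are at most $2N^2$ such sets. So with $Q_N$-probability at least
$1-e^{-N}$, all of them satisfy
\begin{equation}\label{rows}
E(\Gamma)\le C(\beta N+N^2/\ell).
\end{equation}
An increment of $u$ in the block of $x$ is at most $C+CE_x/\beta$. Any two
vertices of $S_N$ are joined by a path of at most $CN$ edges in the blocks of
two of these sets with $\ell=N$. Therefore \eqref{rows} implies $R_N\le CN$.

\section{Small distance tail estimates}\label{sec-small}
Assume \eqref{rows}, and fix $\ell$ and a family of rows as above. Consider
the $\eps$-bent pairs $x,x+\ell\e_1$ on these rows with
$B(x,10b\ell)\subset\Lambda$. By Lemma \ref{bent}, each such square contains
at least $c_\eps\beta\ell$ of the energy $E(\Gamma)$. A site lies in at most
$C\ell$ of the squares. So there are at most $C_\eps(N+N^2/(\beta\ell))$ such
pairs. Sum over the $\ell$ shifts, and add the $CN\ell$ pairs near the
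boundary. This gives the bound in Theorem \ref{general}. Columns are treated
in the same way.

Now take $\eps=|A\e_1|/2$ and $\ell=\lfloor cN\rfloor$ with $c$ small. For
large $\beta$, at least half of the pairs are not $\eps$-bent, and these
satisfy $|u(x+\ell\e_1)-u(x)|\ge\eps\ell$. This completes the proof of Theorem
\ref{general}. \qed

\section{Proof of Proposition \ref{ground}}\label{sec-ground}
The energy of a unit square, or \emph{cell}, is
\[
\Psi_0=\frac12\sum_{\text{4 sides}}\big(|z|^2+\lambda V(z)\big)
+\lambda\sum_{\text{2 diagonals}}V(z),
\]
where $z$ is the increment of $u$. Away from the boundary, the sum of $\Psi_0$
over cells counts each spring and each pair with $|x-y|=1$ exactly once.

\subsection{Kernels close to the cube}\label{sec-cube}
Let $\rho=\mathbf1_{K_\delta}+\eps\rho_1$, where
\[
K_\delta=\Big\{z:|z_i|+\delta\sum_{j\ne i}z_j^2\le\tfrac12
\text{ for all }i\Big\}.
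\]
Here $\rho_1$ is a smooth kernel, supported in $[-0.7,0.7]^D$ and positive on
$[-0.6,0.6]^D$. We take $\lambda$ large, then $\delta$ small, then $\eps$
small.

First let $\eps=0$. The function $|z|^2+\lambda V(z)$ equals $1$ at $\e_1$. If
$|z|\le1$ and $z$ is at distance at least $1/10$ from every $\pm\e_i$, then
$V(z)\ge c(D)$ for small $\delta$. So for $\lambda\ge\lambda_D$ all minimizers
are within $1/10$ of some $\pm\e_i$. For $z=(z_1,z')$ within $1/10$ of $\e_1$,
put $s=1-z_1-\delta|z'|^2/2$. Slicing $K_\delta\cap(K_\delta+z)$ along $\e_1$
gives
\[
V(z)\ge J(s):=\int_{\{w\in\R^{D-1}:|w|\le1/4\}}(s-2\delta|w|^2)_+\,dw,
\]
with equality if $s\le\delta/8$. Hence
\[
|z|^2+\lambda V(z)\ge(1-s)^2+\lambda J(s)+|z'|^2/2 .
\]
The function $J$ is convex and is smooth on $(0,\delta/8)$. Also $J'(0)=0$,
and $J'(\delta/8)$ is a positive constant depending only on $D$. After
increasing $\lambda_D$, the minimizers are therefore exactly $\pm r\e_i$ for
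some $r\in(1-\delta/8,1)$, and they are nondegenerate. Since
$r/2+\delta r^2/4>1/2$, $V$ vanishes near $r(\e_1+\e_2)$. As $V(0)>0$, the
minimizers of $\Psi_0$ are exactly the squares with sides $\pm r\e_i$,
$\pm r\e_j$, $i\ne j$, and these too are nondegenerate.

Taking $\eps>0$ changes $V$ by a smooth function of $C^2$ norm $O(\eps)$. So
$\Psi_0$ has exactly one minimizer near each square, and no others. By
uniqueness it has the symmetries of the square, and so it is again such a
square, with a slightly different $r$. Now $V(r(\e_1+\e_2))>0$, while $V$
vanishes outside $[-1.4,1.4]^D$.

Take $b=1$, $Ax=r(x_1,x_2,0,\dots,0)$ and
$Y=B(0,1)\cup\{\pm2\e_1,\pm2\e_2\}$. Let
\[
W(\xi)=\frac14\sum_{\text{4 cells}}(\Psi_0-\min\Psi_0)
+\lambda\sum_{i=1}^2V\big(\xi(\e_i)-\xi(-\e_i)\big).
\]
If $W(\xi)=0$, the four cells are squares. The last sum then rules out folds
by $90$ or $180$ degrees, so $\xi\in GA$. Nondegeneracy and quadratic growth
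give (P1). Properties (P2) and (P3) are immediate.

\subsection{The cube in high dimension}
Now $V(z)=\prod_i(1-|z_i|)_+=\exp(-\sum_i\psi(z_i))$, where
$\psi(t)=-\log(1-|t|)_+$. In this subsection constants are independent of $D$,
and norms are the standard Euclidean ones.

\emph{Step 1: the parameters.} For $p>q>0$ let $A$ have the rows $(p,q)$,
$(p,-q)$, $(q,p)$, $(q,-p)$, each $D/4$ times. Define $\alpha,\alpha'$ by
\begin{equation}\label{stat}
\begin{aligned}
2p&=\frac{\alpha}{1-p}+\frac{\alpha'}{1-p-q}+\frac{\alpha'}{1-p+q},\\
2q&=\frac{\alpha}{1-q}+\frac{\alpha'}{1-p-q}-\frac{\alpha'}{1-p+q}.
\end{aligned}
\end{equation}
With $g=p-q$ we find $\alpha'=gs_1$ and $\alpha=2qs_2$. Here and below, $s_i$
are smooth functions of $(p,q)$ equal to $1$ at the origin. We want
$\alpha=\lambda V(A\e_1)$ and $\alpha'=\lambda V(A(\e_1+\e_2))$. The ratio of
these two equations reads
\[
\log\frac{gs_1}{2qs_2}+\frac D2\,(gs_3+q^2s_4)=0 .
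\]
For $q\in[D^{-3/4},2D^{-3/4}]$ it has a solution $g(q)\asymp D^{-1}\log D$,
with $g'(q)\asymp D^{-1/4}$. The first equation then defines $\lambda$ as a
continuous increasing function of $q$.

Let $b=\lceil3D^{3/4}\rceil$ and $Y=B(0,b)$. For $y\notin Y$, some coordinate
of $Ay$ has modulus at least $p|y|\ge3$. We restrict to those $q$ for which
\begin{equation}\label{dio}
\dist(py_1+qy_2,\{-1,0,1\})>D^{-10}\qquad\text{for }0<|y|\le b .
\end{equation}
This is a nonempty open set. Indeed, $(g/q)'\asymp-D^{1/2}\log D$. So for
$\iota\in\{-1,0,1\}$ the function $(py_1+qy_2-\iota)/q$ has derivative of
modulus at least $1$, except in the trivial case $y_1=\iota=0$. The excluded
set therefore has measure $O(b^2D^{-9})$.

Put $\mu=\lambda V(2A\e_1)\le e^{-cD^{1/4}}$. Using
$\sum_i|(Ay)_i|\ge D(p+q)|y|/2$ and $Dq^2\le1$, we get
$\lambda V(Ay)\le C\mu$ for $|y|\ge2$, and $\lambda V(A(2,1))\ge c\mu$.

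\emph{Step 2: one cell.} Let $\tilde\psi=\min(\psi,D^{1/3})$. For the
increment $z$ along a side or diagonal $y$, put
$\varsigma=\sum_i\tilde\psi(z_i)+\log V(Ay)$. Then
\[
V(z)\ge V(Ay)\big(1-\varsigma+c\min(1,\varsigma^2)\big).
\]
This is convexity of the exponential if no coordinate is truncated. Otherwise
the right side is negative. Hence
\begin{equation}\label{cell}
\Psi_0(u)-\Psi_0(A)\ge\sum_i\big(w(u^i)-w(A^i)\big)
+c\alpha'\sum_{\text{sides, diagonals}}\min(1,\varsigma^2),
\end{equation}
where, for a scalar field with increments $\varphi$,
\[
w=\frac12\sum_{\text{sides}}\big(\varphi^2-\alpha\tilde\psi(\varphi)\big)
-\alpha'\sum_{\text{diagonals}}\tilde\psi(\varphi).
\]
Since $\tilde\psi(t)\le|t|+CD^{1/3}t^2$, we have
$w\ge\frac14\sum_{\text{sides}}\varphi^2-Cq^2$. So we need only consider
increments of size $O(q)$. Write the side increments as $q(s\pm t)$ and
$q(s'\pm t)$. The diagonal increments are then $q(s\pm s')$. Since
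$\psi(\varphi)=\max_\pm(-\log(1\mp\varphi))$, the function $w/q^2$ is a
minimum of finitely many smooth functions. Each is within $O(q)$, in $C^2$, of
a quadratic
\[
s^2+s'^2+2t^2-2l_1-2l_2-2\kappa l_3,\qquad
\kappa=\alpha'/q\asymp D^{-1/4}\log D,
\]
where $l_1\in\{\pm s,\pm t\}$, $l_2\in\{\pm s',\pm t\}$ and
$l_3\in\{\pm s,\pm s'\}$. Eight of these quadratics have minimum
$-(1+\kappa)^2-1$. All the others have a minimum larger by at least
$\kappa\gg q$. By \eqref{stat} and symmetry, the minimizers of $w$ are
therefore the eight linear maps $(\pm p,\pm q)$, $(\pm q,\pm p)$. Moreover
$w-\min w$ is at least $c\kappa$ times the squared distance to them.

By \eqref{cell}, the minimizers of $\Psi_0$ are the linear maps with rows
among these eight, such that half the rows start with $\pm p$ and half have
entries of equal sign. Also $\Psi_0-\min\Psi_0$ is at least $D^{-C}$ times the
squared distance to this set.

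\emph{Step 3: one block.} Let $\Psi=\Psi_1+\Psi_2$. Here $\Psi_1$ is the
average of $\Psi_0$ over the cells of the block, and $\Psi_2$ is the sum over
$2\le|y|\le b$ of the average of $\frac\lambda2V(\xi(x+y)-\xi(x))$ over
positions in the block. Let $\cM$ be the finite set of block configurations in
which every cell minimizes $\Psi_0$, and let $\delta=\dist(\xi,\cM)$. By Step
2, $\Psi_1-\Psi_1(A)\ge D^{-C}\delta^2$.

On $\cM$ each coordinate is a function of $x_1$ plus a function of $x_2$.
Their increments have moduli $(p,q)$ for half of the coordinates, and $(q,p)$
for the rest. The two diagonals $z,z'$ of a rectangle, possibly degenerate,
have coordinates $a_i\pm a_i'$. The product
$(1-|a_i+a_i'|)_+(1-|a_i-a_i'|)_+$ is nonincreasing in $|a_i|$ and in
$|a_i'|$. So if $y$ is a diagonal of the rectangle,
\[
V(z)+V(z')\ge2\sqrt{V(z)V(z')}\ge2V(Ay).
\]
The same argument with $1-C\delta$ in place of $1$, together with
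\eqref{dio}, gives $\Psi_2\ge\Psi_2(A)-\mu D^C\delta$ everywhere.

At and near a point of $\cM\setminus GA$ we gain an additional $\mu D^{-C}$.
If some coordinate is not linear, it has two consecutive opposite increments,
and the corresponding value of $V$ is at least $(1+q)V(2A\e_1)$. Otherwise the
number $j$ of rows equal to $\pm(p,q)$ differs from $D/4$. Then for $y=(2,1)$,
\[
|\log(V(z)/V(z'))|=|2j-D/2|\,(2g+O(q^2))\ge1/D,
\]
so the first inequality above is strict by a factor $1+D^{-C}$. Thus
\begin{equation}\label{block}
\Psi-\Psi(A)\ge D^{-C}\delta^2-\mu D^C\delta
+\mu D^{-C}\mathbf1_{\{\dist(\xi,\cM\setminus GA)\le D^{-C}\}} .
\end{equation}

\emph{Step 4: a null Lagrangian.} By \eqref{dio}, $\Psi$ is smooth in a ball
$\mathcal O$ of radius $D^{-C}$ about $A$. The first two derivatives of
$\Psi_2$ there are at most $\mu D^C$, so the Hessian of $\Psi$ is at least
$D^{-C}$. Let $A'$ minimize $\Psi$ among the linear maps in $\mathcal O$. Then
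$|A'-A|\le\mu D^C$, and $A'$ has the same stabilizer in $G$ as $A$.

The differential $l=d\Psi(A')$ has norm at most $\mu D^C$ and vanishes on
linear maps. We remove it by subtracting a discrete null Lagrangian, a device
also used in \cite{ABKM}. The functional $l$ is a combination of differences
of increments along neighboring parallel edges. Two such edges occupy the same
position in two cells of the block. So $l(\xi)=\sum_ol_o(\xi|_o)$, summed over
cells $o$, where the $l_o$ are linear functionals on a standard cell and
$\sum_ol_o=0$. By averaging, we may take each $l_o$ invariant under the
stabilizer of $A'$.

Let $\vartheta_o$ be the $G$-invariant function equal to
$\chi(D^{C'}|\zeta-A'|)\,l_o(\zeta-A')$ near $A'$, and to zero away from
$GA'$. We take $C'$ so large that its support contains no minimizer of
$\Psi_0$ outside $GA$. Put $\Theta(\xi)=\sum_o\vartheta_o(\xi|_o)$. Its $C^2$
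norm is at most $\mu D^C$, and $|\Theta|\le\mu D^C(\delta+\mu)$. Since
$\sum_o\vartheta_o=0$, we have $\sum_{x\in\Lambda}\Theta(\nabla_xu)=O(N)$ for
fixed $D$.

Set $W=\Psi-\Theta-\Psi(A')$. On $\mathcal O$ it is uniformly convex, with a
critical point and a zero at $A'$. Outside $G\mathcal O$ it is positive and
grows quadratically. This follows from \eqref{block}, because
$\Psi(A')\le\Psi(A)$ and $\mu$ is smaller than any power of $1/D$. So (P1) and
(P2) hold with $A'$ in place of $A$. Finally, $\sum_{x\in\Lambda}\Psi(\nabla_xu)$
counts each spring and each pair with difference in $Y$ at most once, and
exactly once away from the boundary. This gives (P3). \qed

\end{document}
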